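\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,theorem}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\A{{\cal A}}
\def\E{{\cal E}}
\def\T{{\cal T}}
\def\G{{\cal G}}
\def\X{{\cal X}}
\def\jx{\langle x\rangle}
\def\sgn{\mathop{\rm sgn}}
\def\Proof{{\smallskip\noindent{\em Proof. }}}
\def\endProof{{\hfill$\bullet$\medskip}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
{\theorembodyfont{\normalfont\rmfamily}\newtheorem{remark}[theorem]{Remark}}

\begin{document}

\title{Navier--Stokes flows in $\R^3$\\ as analytic images of heat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an analytic change of the unknown which turns the heat equation into the Navier--Stokes equations, near the origin of a space of localized vector fields in $\R^3$. It is independent of time and commutes with rotations, translations and dilations. Every Leray solution issued from a Schwartz datum, of any size, is after a finite time the exact image of a heat flow. No such linearization exists in the Sobolev spaces $H^m$.
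\end{abstract}

\section{Introduction and main results}

We study the long-time dynamics of a viscous incompressible fluid that occupies $\R^3$ and on which no force acts. Its velocity solves
$$
\left\{
\begin{array}{l}
\partial_t u-\Delta u+\P\nabla\cdot(u\otimes u)=0\\
u(x,0)=a(x)\\
\nabla\cdot u=0,
\end{array}
\right.
\eqno\hbox{(NS)}
$$
where $\P$ is the orthogonal projector onto divergence-free fields.

A flow with localized data is typically $O(|x|^{-4})$ and $O(t^{-2})$, and no better \cite{DS,BM,MS}. Brandolese \cite{B} showed that polyhedral symmetry improves these rates, up to $|x|^{-8}$ and $t^{-4}$. Gallay and Wayne \cite{GW} showed that the flows decaying faster than a given power of $t$ form an invariant manifold; as noted in \cite{B}, their method exhibits no point of it. In these works, and in the asymptotic expansions of \cite{Ca,FM,Ya}, the flow is described up to a remainder.

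Behind such results lies a more basic question. Can the nonlinear term be removed altogether by a change of the unknown, as in Poincar\'e's theorem for a stable equilibrium, or in the Cole--Hopf transformation? In a periodic box resonances prevent this, and one obtains instead the nonlinear normal form of Foias and Saut \cite{FS,FHS}. The whole space looks worse. The spectrum is continuous and reaches $0$, and any two orthogonal frequencies are resonant, since then $|\eta|^2+|\eta'|^2=|\eta+\eta'|^2$. We shall prove that for localized flows the answer is nevertheless positive.

We measure localization with the generators of the symmetry group of (NS):
$$
\partial_j a,\qquad L_ja=(x\times\nabla)_ja-e_j\times a\quad(j=1,2,3),\qquad Sa=x\cdot\nabla a+a .
$$
We write $Z^\alpha$ for a word of length $|\alpha|$ in these seven operators, and $|\cdot|_\gamma$ for the norm of $\dot H^\gamma(\R^3)$. Let $\A$ be the Hilbert space of real divergence-free fields such that
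$$
\|a\|^2=\sum_{|\alpha|\le 8}|Z^\alpha a|_{-1/2}^2<\infty .
$$
It is embedded in $H^{15/2}$. It contains the divergence-free Schwartz fields and, unlike them, it is preserved by (NS).

\begin{theorem}\label{th1}
There exist $\rho,C>0$ and continuous homogeneous polynomials $\Phi_n:\A\to\A$ of degree $n$, with $\|\Phi_n(b)\|\le(C\|b\|)^n$, such that the map
$$\Phi(b)=b+\sum_{n\ge2}\Phi_n(b)$$
has the following properties.
\begin{enumerate}
\item $\Phi$ is an analytic diffeomorphism between two neighborhoods of $0$ in $\A$.
\item If $\|b\|<\rho$, the strong solution of (NS) with datum $\Phi(b)$ is
\begin{equation}\label{conj}
u(t)=\Phi(e^{t\Delta}b),\qquad t\ge0 .
\end{equation}
Every datum with $\|a\|<\rho/2$ is of this form.
\item Each $\Phi_n$ commutes with $O(3)$, with translations, and with the dilations $b\mapsto\lambda b(\lambda\,\cdot)$.
\item The solution \eqref{conj} extends to a bounded holomorphic $H^7$-valued function on the whole half-plane ${\rm Re}\,t>0$.
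\end{enumerate}
\end{theorem}

The $\Phi_n$ are given by an explicit recursion, see \eqref{rec}. We denote by $\Psi$ the local inverse of $\Phi$.

The next theorem has no smallness assumption. Let $\G$ be the set of data in $\A$ whose strong solution is global. By a {\em Leray solution\/} we mean a Leray--Hopf weak solution satisfying the strong and the local energy inequalities. Such solutions exist for all data in $L^2$ \cite{Le,CKN}.

\begin{theorem}\label{th2}
Let $u$ be a Leray solution with a Schwartz datum, or the strong solution with a datum in $\G$. For every large $T$ there is $b\in\A$, with $\|b\|<\rho$, such that
\begin{equation}\label{late}
u(t)=\Phi(e^{(t-T)\Delta}b)\qquad\hbox{for all }t\ge T.
\end{equation}
For $\xi\ne0$, the vector $W_\xi=e^{T|\xi|^2}\widehat b(\xi)$ does not depend on $T$. The set $\G$ is open, the functions $W_\xi:\G\to\C^3$ are real analytic, they separate the points of $\G$, and
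\begin{equation}\label{koop}
W_\xi(u(t))=e^{-t|\xi|^2}\,W_\xi(a)\qquad(a\in\G,\ t\ge0).
\end{equation}
\end{theorem}

Conversely, every heat flow in $\A$ tends to $0$, and is therefore mapped by $\Phi$, for large $t$, to a Navier--Stokes flow. So the two equations have the same germs of solutions at $t=+\infty$. By \eqref{koop}, the $W_\xi$ diagonalize (NS) on the whole of $\G$.

Every linear structure of the heat equation now has a nonlinear counterpart. Here are three of them.

\begin{corollary}\label{cor}
Let $u,u'$ be solutions with sufficiently small data in $\A$, and let $h=\Psi(u)$, $h'=\Psi(u')$ be the corresponding heat flows.
\begin{enumerate}
\item For all $t\ge0$,
$$
\tfrac12\|h-h'\|\le\|u-u'\|\le\tfrac32\|h-h'\|,\qquad \|u-h\|\le C\|h\|^2 .
$$
Hence, for any rate $\vartheta(t)>0$, the small data for which $\|u(t)\|=O(\vartheta(t))$ are the image under $\Phi$ of a piece of a linear subspace.
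\item For every $\Lambda>0$, the small fields $\Phi(b)$ with ${\rm supp}\,\widehat b\subset\{|\xi|^2\le2\Lambda\}$ form an analytic manifold, invariant near $0$. It carries a solution $\tilde u$ such that $\|u(t)-\tilde u(t)\|\le Ce^{-\Lambda t}\|u(0)\|$.
\item Let $G$ be a closed subgroup of $O(3)$ and $h^G$ the average of $h$ over $G$. Then $u^G=\Phi(h^G)$ is a $G$-invariant solution of (NS). At every time, $\|u-u^G\|$ is at most three times the distance from $u$ to the $G$-invariant fields.
\end{enumerate}
\end{corollary}

The first statement is an analytic version, for all rates, of the manifolds of \cite{GW}. The second gives inertial manifolds although there is no spectral gap. The third shows that every small flow has a symmetric part which evolves on its own.

\begin{remark}
Localization cannot be dropped from Theorem~\ref{th1}: we prove in section~\ref{sec5} that (NS) has no $C^2$ linearization in $H^m$ or in $\dot H^{1/2}$. Our results say nothing about singularities before the time $T$ of Theorem~\ref{th2}. They do not cover the plane, where the decay used in Lemma~\ref{decay} fails.
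\end{remark}

The proof goes through imaginary time. For $t=is$, (NS) becomes a Schr\"odinger system, and we take for $b$ the mean of its scattering states at $s=+\infty$ and $s=-\infty$. This choice keeps $b$ real, and it replaces the vanishing divisors by principal values. Analyticity then carries the conjugacy back to real time.

The closest earlier work is that of McKean and Shatah \cite{McS}. They reduced scalar Schr\"odinger and heat equations with power nonlinearities to linear form near the origin, and the idea of treating the two equations together is theirs. See also \cite{Ni} for Poincar\'e's method in infinite dimension. The Schr\"odinger system met here is quadratic, which is the Strauss exponent in $\R^3$. It is nonlocal, and it contains a derivative that we cannot afford to lose, since $\Phi$ must be inverted. Global existence for quadratic Schr\"odinger equations in $\R^3$ is studied in \cite{HMN,GMS}. We combine the smoothing estimates of Kenig, Ponce and Vega \cite{KPV} with Klainerman's vector field method \cite{Kl}, using the scaling field as in \cite{HMN}. To our knowledge, no exact linearization of (NS) in the whole space was previously available.

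Section~\ref{sec2} collects the linear estimates. Theorem~\ref{th1} and Corollary~\ref{cor} are proved in section~\ref{sec3}, and Theorem~\ref{th2} in section~\ref{sec4}. Section~\ref{sec5} contains explicit examples and the optimality result.

\section{Symmetries and linear estimates}\label{sec2}

Until the end of section~\ref{sec3} fields are complex valued, and $\A_\C$ is the complexification of $\A$. A similarity $x\mapsto\lambda Px+y$, with $\lambda>0$ and $P\in O(3)$, acts on vector fields $b(x)$, $v(s,x)$ and on matrix fields $F(s,x)$ by
$$
\lambda P^Tb(\lambda Px+y),\qquad \lambda P^Tv(\lambda^2s,\lambda Px+y),\qquad \lambda^2P^TF(\lambda^2s,\lambda Px+y)P .
$$
We use the same letters $\partial_j,L_j,S$ for the generators of the three actions. Thus $S=2s\partial_s+x\cdot\nabla+1$ on $v$, and $S=2s\partial_s+x\cdot\nabla+2$ on $F$. Each generator obeys Leibniz's rule on $v\otimes v'$. The group acts boundedly on $\A_\C$, and $O(3)$ acts unitarily.

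A radial multiplier $m(D)$ commutes with $\partial_j$ and $L_j$, and
$Sm(D)=m(D)S-(\xi\cdot\nabla m)(D)$. Therefore
\begin{equation}\label{mult}
\|m(D)b\|\le C\max_{j\le8}\|(\xi\cdot\nabla)^jm\|_\infty\,\|b\| .
\end{equation}
Fix a smooth radial $\chi$, equal to $1$ for $|\xi|^2\le3/2$ and to $0$ for $|\xi|^2\ge2$. From the same commutation rule and dominated convergence we get the following facts.
\begin{itemize}
\item The heat semigroup is strongly continuous on $\A_\C$, it is bounded by some $C_1\ge1$, and $e^{t\Delta}b\to0$ as $t\to\infty$.
\item $\chi(D/k)b\to b$ as $k\to\infty$.
\item If $\widehat b$ has compact support, then $z\mapsto e^{z\Delta}b$ is an entire $\A_\C$-valued function.
\end{itemize}

We now recall the local smoothing estimates (see \cite{KPV,KPV2}). Set $\jx=(1+|x|^2)^{1/2}$.

\begin{proposition}\label{smooth}
For $\sigma>1/2$,
\begin{align}
\|\jx^{-\sigma}e^{is\Delta}b\|_{L^2(\R^4)}&\le C|b|_{-1/2},\label{ls1}\\
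\Bigl\|\jx^{-\sigma}\nabla\int_{\pm(s-s')>0}e^{i(s-s')\Delta}f(s')\,ds'\Bigr\|_{L^2(\R^4)}&\le C\|\jx^{\sigma}f\|_{L^2(\R^4)}.\label{ls2}
\end{align}
\end{proposition}

From now on $\sigma=5/8$. For $v\in C(\R,\dot H^{-1/2})$ and for matrix fields $F$ we put
$$
\|v\|_X=\|\jx^{-\sigma}v\|_{L^2(\R^4)}+\sup_s|v(s)|_{-1/2},\qquad \|F\|_Y=\|\jx^\sigma F\|_{L^2(\R^4)} .
$$
Our two basic operators are
$$
\E b(s)=e^{is\Delta}b,\qquad
\T F(s)=-\frac i2\int_\R\sgn(s-s')\,e^{i(s-s')\Delta}\,\P\nabla\cdot F(s')\,ds' .
$$

\begin{lemma}\label{lin}
The operators $\E:\dot H^{-1/2}\to X$ and $\T:Y\to X$ are bounded, and $v=\E b+\T F$ solves
\begin{equation}\label{schr}
\partial_sv=i\Delta v-i\,\P\nabla\cdot F .
\end{equation}
Both operators commute with similarities, and $\T$ commutes with translations in $s$ and with $F(s)\mapsto\overline{F(-s)}$. If $Z^\alpha b\in\dot H^{-1/2}$ and $Z^\alpha F\in Y$ for $|\alpha|\le k$, then for these $\alpha$
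\begin{equation}\label{comm}
Z^\alpha v=\E Z^\alpha b+\T Z^\alpha F,\qquad Z^\alpha\bigl(v(0)\bigr)=(Z^\alpha v)(0).
\end{equation}
\end{lemma}

\Proof
The bound for $\E$ is \eqref{ls1}. Write $\P\nabla\cdot F=\sum_j\partial_j\P F_j$. Since $\jx^{2\sigma}$ is an $A_2$ weight, $\P$ is bounded on $L^2(\jx^{2\sigma}dx)$. The weighted part of $\|\T F\|_X$ is then controlled by \eqref{ls2}. The other part, and the continuity in $s$, follow from the dual of \eqref{ls1},
$$
\Bigl|\int e^{-is\Delta}f(s)\,ds\Bigr|_{1/2}\le C\|\jx^\sigma f\|_{L^2(\R^4)} .
$$
Equation \eqref{schr} and the invariance properties are checked for $F\in C_c^\infty$ by differentiation and changes of variables, and extend by density.

Let $g_\tau$ be the one-parameter group with generator $Z$. If $F,ZF\in Y$, then $\tau\mapsto g_\tau F$ is $C^1$ in $Y$. Hence $g_\tau\T F=\T g_\tau F$ is $C^1$ in $X$, with derivative $\T ZF$ at $\tau=0$. The same applies to $\E$. Restriction to $s=0$ is continuous on $X$ and commutes with $g_\tau$. This proves \eqref{comm} for one letter, and we iterate.
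\endProof

\section{Linearization of small flows}\label{sec3}

\paragraph{Space decay in imaginary time}
To estimate $v\otimes v'$ in $Y$ we need one factor to be $O(\jx^{-2\sigma})$, uniformly in $s$. The next lemma provides exactly this.

\begin{lemma}\label{decay}
Let $v=\E b+\T F$ and $K=\sum_{|\alpha|\le4}\bigl(|Z^\alpha b|_{-1/2}+\|Z^\alpha F\|_Y\bigr)$. Then
$$|v(s,x)|\le CK\jx^{-5/4}\qquad\hbox{for all }(s,x).$$
\end{lemma}

\Proof
By Lemma~\ref{lin}, $|Z^\alpha v(s)|_{-1/2}\le CK$ for $|\alpha|\le4$. By interpolation, $\|Z^\alpha v(s)\|_2\le CK$ for $|\alpha|\le3$. In particular $v$ is continuous and bounded by $CK$. It is thus enough to treat $r=|x|\ge1$ and almost every $s$.

We keep $r$ fixed. By Cauchy--Schwarz in $\xi$, we have $\|\chi(rD)v(s)\|_\infty\le CKr^{-2}$. It remains to bound $(1-\chi(rD))v(s)$ on the sphere of radius $r$. For a word $L^\alpha$ in the rotations, with $|\alpha|\le2$, let
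$$
v'=L^\alpha v,\qquad F'=L^\alpha F,\qquad g=(1-\chi(rD))\,v'(s).
$$
By Sobolev's embedding on $S^2$, the lemma will follow from
\begin{equation}\label{goal}
I:=r^2\int_{S^2}|g(r\theta)|^2\,d\theta\le CK^2r^{-1/2}.
\end{equation}
Note that $\|g\|_2+\|\nabla g\|_2\le CK$.

{\em Step 1: the source at fixed time.} Let $\phi(s)=\|F'(s)\|_2^2$. Dilating $F'$ by $\lambda$ changes $\phi(s)$ into $\lambda\phi(\lambda^2s)$. Differentiating at $\lambda=1$ gives
$$(s\phi)'=\tfrac12\phi+{\rm Re}\,\langle SF'(s),F'(s)\rangle .$$
The right-hand side has $L^1$ norm at most $CK^2$. Since $\phi$ is integrable, $s\phi$ tends to $0$ at infinity. Therefore
\begin{equation}\label{Fs}
\|F'(s)\|_2\le CK|s|^{-1/2}.
\end{equation}

{\em Step 2: the Galilean field.} Let $J=x+2is\nabla=e^{is\Delta}\,x\,e^{-is\Delta}$. We claim that
\begin{equation}\label{Jg}
\|Jg\|_2\le CK(r+|s|)^{1/2}.
\end{equation}
Put $p(\xi)=e^{is|\xi|^2}\widehat{v'}(s,\xi)$. Up to a constant, $\|Jg\|_2$ is the $L^2$ norm of $\nabla_\xi[(1-\chi(r\xi))p]$. This function vanishes for $|\xi|\le1/r$ and is bounded by
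$$
C|\xi|^{-1}\bigl(|p|+|\xi\times\nabla p|+|\xi\cdot\nabla p|\bigr).
$$
The first two terms in the bracket are controlled by the Fourier transforms of $v'$ and $L_jv'$. The third is the modulus of the Fourier transform of $(x\cdot\nabla+2is\Delta+3)v'$. By \eqref{schr},
$$
(x\cdot\nabla+2is\Delta+3)v'=(S+2)v'+2is\,\P\nabla\cdot F' .
$$
As $|\xi|^{-1}\le r^{1/2}|\xi|^{-1/2}$ for $|\xi|\ge1/r$, we obtain
$$
\|Jg\|_2\le Cr^{1/2}\sum_{|\beta|\le1}|Z^\beta v'(s)|_{-1/2}+C|s|\,\|F'(s)\|_2 .
$$
Together with \eqref{Fs}, this proves \eqref{Jg}.

{\em Step 3: the trace on the sphere.} Integrating the radial derivative of $|g|^2$ from $r$ to infinity gives $I\le2\|g\|_{L^2(|y|\ge r)}\|\nabla g\|_2$. We may also replace $g$ by $e^{-i|y|^2/4s}g$, whose gradient has modulus $|Jg|/(2|s|)$. Thus
$$
I\le2\|g\|_{L^2(|y|\ge r)}\min\Bigl\{\|\nabla g\|_2,\ \frac{\|Jg\|_2}{2|s|}\Bigr\}.
$$
If $|s|\ge r$, the second entry and \eqref{Jg} give $I\le CK^2|s|^{-1/2}\le CK^2r^{-1/2}$. If $|s|\le r$, we use
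$$
\|g\|_{L^2(|y|\ge r)}\le r^{-1}\|yg\|_2\le r^{-1}\bigl(\|Jg\|_2+2|s|\,\|\nabla g\|_2\bigr).
$$
We multiply the first term on the right by the first entry of the minimum, and the second term by the second entry. This gives $I\le4r^{-1}\|Jg\|_2\|\nabla g\|_2\le CK^2r^{-1/2}$. So \eqref{goal} holds in both cases.
\endProof

\paragraph{Construction of $\Phi$}
Let $\X$ be the Banach space with norm
$$
\|v\|_\X=\sum_{|\alpha|\le8}\|Z^\alpha v\|_X+\sum_{|\alpha|\le4}\|\jx^{5/4}Z^\alpha v\|_{L^\infty(\R^4)} .
$$
It is embedded in the bounded continuous functions from $\R$ to $H^7$. Applying Lemma~\ref{lin}, and Lemma~\ref{decay} to $Z^\alpha v$ for $|\alpha|\le4$, we find for $v=\E b+\T F$
\begin{equation}\label{linear}
\|v\|_\X+\|v(0)\|\le C\|b\|+C\sum_{|\alpha|\le8}\|Z^\alpha F\|_Y .
\end{equation}
For $|\alpha|\le8$, the field $Z^\alpha(v\otimes v')$ is a sum of terms $Z^\beta v\otimes Z^\gamma v'$ in which one word, say $\beta$, has length at most $4$. Since $2\sigma=5/4$,
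$$
\|Z^\beta v\otimes Z^\gamma v'\|_Y\le\|\jx^{5/4}Z^\beta v\|_\infty\,\|\jx^{-\sigma}Z^\gamma v'\|_{L^2(\R^4)}\le\|v\|_\X\|v'\|_\X .
$$
Hence there is $C_0\ge1$ such that
$$
\|\E b\|_\X\le C_0\|b\|,\qquad \|\T(v\otimes v')\|_\X+\|\T(v\otimes v')(0)\|\le C_0\|v\|_\X\|v'\|_\X .
$$
No derivative has been lost. We define
\begin{equation}\label{rec}
v_1[b]=\E b,\qquad v_n[b]=\sum_{j=1}^{n-1}\T\bigl(v_j[b]\otimes v_{n-j}[b]\bigr),\qquad \Phi_n(b)=v_n[b](0).
\end{equation}
These are continuous homogeneous polynomials in $b$. The Catalan numbers being at most $4^n$, both $\|v_n[b]\|_\X$ and $\|\Phi_n(b)\|$ are bounded by $(4C_0^2\|b\|)^n$. So $v[b]=\sum_nv_n[b]$ and $\Phi(b)=v[b](0)$ are holomorphic on a ball of $\A_\C$. Moreover $v=v[b]$ satisfies $v=\E b+\T(v\otimes v)$, and by \eqref{schr}
\begin{equation}\label{imag}
\partial_sv=i\bigl(\Delta v-\P\nabla\cdot(v\otimes v)\bigr).
\end{equation}

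By Lemma~\ref{lin} and induction on $n$, the $\Phi_n$ commute with similarities, and $v_n[\bar b](s)=\overline{v_n[b](-s)}$. In particular $\Phi$ commutes with complex conjugation, and maps real fields to real fields.

Choose $\rho_0$ so small that $\|D\Phi-{\rm Id}\|\le1/2$ on the ball $B(\rho_0)$ of $\A_\C$. Then
\begin{equation}\label{bilip}
\|\Phi(b)-\Phi(b')-(b-b')\|\le\tfrac12\|b-b'\|\qquad\hbox{on }B(\rho_0).
\end{equation}
Thus $\Phi$ is biholomorphic from $B(\rho_0)$ onto an open set, and $\Phi(B(r))\supset B(r/2)$ for $r\le\rho_0$. Its inverse $\Psi$ commutes with conjugation and with $O(3)$. We set $\rho=\rho_0/C_1$. This proves parts 1 and 3 of Theorem~\ref{th1}, and the last sentence of part 2.

\paragraph{Return to real time}
Let $\|b\|<\rho$, so that $e^{t\Delta}b\in B(\rho_0)$ for all $t\ge0$. We define a function on the closed right half-plane by
\begin{equation}\label{ext}
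u(t+is)=v[e^{t\Delta}b](s),\qquad t\ge0,\ s\in\R .
\end{equation}
It is bounded and continuous with values in $H^7$, and $u(t)=\Phi(e^{t\Delta}b)$ for real $t$.

Assume first that $\widehat b$ has compact support. Since $\T$ commutes with translations in $s$, induction in \eqref{rec} gives
$$
v_n[e^{i\tau\Delta}b'](s)=v_n[b'](s+\tau)\qquad(\tau\in\R)
$$
for every $b'\in\A_\C$ whose Fourier transform has compact support. Fix $t_0>0$ and $s_0\in\R$. For complex $z$ close to $t_0$, the field $e^{z\Delta}b$ stays in $B(\rho_0)$. The last identity, with $b'=e^{({\rm Re}\,z)\Delta}b$ and $\tau={\rm Im}\,z$, shows that
$$
u(z+is_0)=v[e^{z\Delta}b](s_0).
$$
The right-hand side is holomorphic in $z$. So $u$ is holomorphic in the open half-plane, and its complex derivative is $-i\partial_su$. By \eqref{imag}, this derivative equals $\Delta u-\P\nabla\cdot(u\otimes u)$. In other words, $u$ solves (NS).

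For general $b$, we approximate by $\chi(D/k)b$. The corresponding functions \eqref{ext} converge in $H^7$, uniformly on the half-plane. The limit is therefore holomorphic and solves (NS). If $b$ is real, the restriction of $u$ to $t\ge0$ is real and belongs to $C([0,\infty[,H^7)$. It is thus the unique strong solution with datum $\Phi(b)$. The proof of Theorem~\ref{th1} is complete.
\endProof

\paragraph{Proof of Corollary \ref{cor}}
Part 1 follows from \eqref{conj}, \eqref{bilip} and the bounds on the $\Phi_n$.

For part 2, the support condition defines a closed subspace of $\A$, invariant under the heat flow. Take $\tilde u=\Phi(\chi(D/\sqrt\Lambda)h)$. By \eqref{mult}, the operators $\chi(D/\sqrt\Lambda)$ are bounded uniformly in $\Lambda$, so $\tilde u$ is a solution. The symbol of $(1-\chi(D/\sqrt\Lambda))e^{t\Delta}$ is supported in $|\xi|^2\ge3\Lambda/2$, so by \eqref{mult} this operator has norm at most $Ce^{-\Lambda t}$. We conclude by part 1.

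For part 3, averaging over $G$ is an orthogonal projection of $\A$ and commutes with $e^{t\Delta}$. Hence $u^G$ is a $G$-invariant solution. Let $w$ be the $G$-invariant field closest to $u(t)$. It is small, and $\Psi(w)$ is $G$-invariant. So, at time $t$,
$$
\|u-u^G\|\le\tfrac32\|h-h^G\|\le\tfrac32\|h-\Psi(w)\|\le3\|u-w\| .\eqno\bullet
$$

\section{Flows of arbitrary size}\label{sec4}

We now show that large flows end up in the ball where Theorem~\ref{th1} applies. In this section time is real, and the operators $Z$ act on the space variables only.

\paragraph{Global strong solutions}
We use two product rules:
\begin{equation}\label{prod}
|fg|_{-1/2}\le C|f|_{1/2}|g|_{1/2},\qquad |fg|_{-1/2}\le C|f|_{-1/2}\bigl(|g|_{1/2}+|g|_{5/2}\bigr).
\end{equation}
The first comes from $\dot H^{1/2}\subset L^3$ and its dual. For the second, multiplication by $g$ is bounded on $L^2$ and on $\dot H^1$, with norm at most $C(\|g\|_\infty+\|\nabla g\|_3)$. It is then bounded on $\dot H^{1/2}$ by interpolation, and on $\dot H^{-1/2}$ by duality.

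\begin{proposition}\label{enter}
The set $\G$ is open in $\A$. For $a\in\G$, the solution belongs to $C([0,\infty[,\A)$, the maps $a\mapsto u(T)$ are real analytic on $\G$, and $\|u(t)\|\to0$ as $t\to\infty$.
\end{proposition}

\Proof
Apply the first rule in \eqref{prod} to $Z^\beta f\otimes Z^\gamma g$ when both words have length at most $7$, and the second when one of them is empty. Together with \eqref{mult}, this gives
$$
\|e^{t\Delta}\P\nabla\cdot(f\otimes g)\|\le Ct^{-1/2}\|f\|\,\|g\| .
$$
By the usual contraction argument, (NS) is locally well posed in $\A$, with analytic dependence on the datum and a lifespan bounded below in terms of $\|a\|$.

Let $a\in\G$. Call {\em level\/} of a word the number of its letters $L_j$ and $S$. Set
$$
E_j=\sum|Z^\alpha u|_{-1/2}^2,\qquad D_j=\sum|Z^\alpha u|_{1/2}^2,
$$
where the sums run over the words of length at most $8$ and level at most $j$. We show by induction on $j$ that $E_j$ is bounded and $D_j$ is integrable.

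A global strong solution becomes small in $\dot H^{1/2}$ at some time, by the energy inequality. It is then classical that $u\in L^\infty(0,\infty;H^{15/2})$ and $\nabla u\in L^2(0,\infty;H^{15/2})$. Moreover $|u\otimes u|_{-1/2}\le C\|u\|_2\|\nabla u\|_2$ is square integrable in time, so $u\in L^\infty\dot H^{-1/2}\cap L^2\dot H^{1/2}$. This is the claim for $j=0$.

Let $j\ge1$ and let $\alpha$ have level at most $j$. The letters $\partial_k$ and $L_k$ commute with the equation, and $S\Delta=\Delta(S-2)$. Hence
\begin{equation}\label{Zeq}
(\partial_t-\Delta)Z^\alpha u=\nabla\cdot f_\alpha ,
\end{equation}
where $f_\alpha$ is a linear combination of terms of two kinds. The first are the $\nabla Z^\beta u$, with $\beta$ shorter than $\alpha$ and of lower level. The second are multipliers of order zero applied to products $Z^\beta u\otimes Z^\gamma u$, of total length at most $8$ and total level at most $j$.

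In such a product, one of the factors has level at most $j-1$. If both words have length at most $7$, we use the first rule in \eqref{prod}. The square of the $\dot H^{1/2}$ norm of that factor is at most $D_{j-1}$, and that of the other factor is at most $E_j$. If one word is empty, the second rule gives the bound $CD_0E_j$. Therefore
$$
|f_\alpha|_{-1/2}^2\le CD_{j-1}(1+E_j).
$$
As long as the solution stays in $\A$, the energy estimate in $\dot H^{-1/2}$ for \eqref{Zeq} gives
$$E_j'+D_j\le CD_{j-1}(1+E_j).$$
Gronwall's lemma completes the induction. In particular $\|u\|^2=E_8$ is bounded, and the solution stays in $\A$ for all time.

We now know that $f_\alpha\in L^2(0,\infty;\dot H^{-1/2})$. By \eqref{Zeq}, for $t\ge t_0$,
$$
|Z^\alpha u(t)|_{-1/2}\le|e^{(t-t_0)\Delta}Z^\alpha u(t_0)|_{-1/2}+C\|f_\alpha\|_{L^2(t_0,\infty;\dot H^{-1/2})}.
$$
Letting $t\to\infty$, and then $t_0\to\infty$, we get $\|u(t)\|\to0$.

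Finally, by the local theory, the solutions with data close to $a$ exist up to any given time $T$ and depend analytically on the datum. If $\|u(T)\|<\rho/2$, those with data close enough to $a$ are global by Theorem~\ref{th1}. So $\G$ is open.
\endProof

\paragraph{Leray solutions}
These are reduced to the previous case by the following lemma.

\begin{lemma}\label{leray}
If $u$ is a Leray solution with a Schwartz datum, then $u(T)\in\G$ for every large $T$.
\end{lemma}

\Proof
By \cite{Le}, $u$ is a strong solution for large times. We fix $T$ in the interior of that range, so that $u(T)\in H^m$ for all $m$. We only have to prove that $u(T)\in\A$.

On some initial interval $[0,t_0]$, $u$ coincides with the smooth solution. On $\R^3\times\,]0,T+1[$ the velocity is in $L^{10/3}$ and the pressure is in $L^{5/3}$. By the $\epsilon$-regularity theorem (\cite{CKN}; see \cite[Lemma 2.2]{ESS}), there is thus $R$ such that $u$ and all its space derivatives are bounded on $\{|x|\ge R\}\times[0,T]$.

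Let $\omega=\nabla\times u$. Let $\zeta$ be smooth, equal to $0$ for $|x|\le R+1$ and to $1$ for $|x|\ge R+2$. For $m\ge0$ and $0<\delta<1$, the weight $w=\jx^m(1+\delta\jx)^{-m-2}$ satisfies $|\nabla w|\le C_mw$. Multiplying the vorticity equation by $\zeta^2w^2\omega$, we find
$$
\frac d{dt}\|\zeta w\omega\|_2^2\le C\|\zeta w\omega\|_2^2+C,
$$
with $C$ independent of $\delta$. Letting $\delta\to0$ gives $\jx^m\omega(T)\in L^2$ for all $m$. By interpolation, $\omega(T)$ is a Schwartz field. Being divergence-free, it has zero mean.

Now $\widehat u=i|\xi|^{-2}\xi\times\widehat\omega$. Hence the Fourier transform of each $Z^\alpha u(T)$ is bounded near the origin and rapidly decreasing at infinity, and $u(T)\in\A$.
\endProof

\paragraph{Proof of Theorem \ref{th2}}
By Proposition~\ref{enter} and Lemma~\ref{leray}, $\|u(T)\|<\rho/2$ for all large $T$. Theorem~\ref{th1} gives \eqref{late} with $b=\Psi(u(T))$. For $T'\ge T$ we then have $\Psi(u(T'))=e^{(T'-T)\Delta}b$. This shows that $W_\xi$ is independent of $T$, and it proves \eqref{koop}.

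On the Fourier side, rotations and dilations span the tangent space at every $\xi\ne0$. So $\widehat b\in H^8_{loc}(\R^3\setminus\{0\})$, and $b\mapsto\widehat b(\xi)$ is a continuous linear map on $\A$. Near a given point of $\G$ the same $T$ can be used for all data, and $W_\xi$ is a composition of analytic maps.

If two data in $\G$ have the same $W_\xi$ for all $\xi\neq0$, their solutions agree for large $t$. Strong solutions are analytic in $t>0$ and continuous at $t=0$, so the two data coincide.
\endProof

\section{Examples and optimality}\label{sec5}

\paragraph{Explicit flows}
Formula \eqref{rec} can be made concrete. Insert a factor $e^{-\epsilon|s|}$ in the integral defining $\Phi_2$, and let $\epsilon\to0$. For a Schwartz field $b$ we find
$$
\widehat{\Phi_2(b)}(\xi)=-\frac{i}{2(2\pi)^3}\ {\rm p.v.}\!\int\frac{(\xi\cdot\widehat b(\eta))\ \widehat\P(\xi)\,\widehat b(\xi-\eta)}{\eta\cdot(\xi-\eta)}\,d\eta .
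$$
This is the first term of Poincar\'e's formal transformation, with a principal value across the resonant sphere.

Let $G$ be a finite subgroup of $O(3)$, and let $b\in\A$ be a small $G$-invariant Schwartz field whose Fourier transform vanishes at the origin to the exact order $n\ge2$. Arbitrarily large $n$ are obtained by applying powers of $\Delta$ to a given invariant field, for instance to the Gaussian fields of \cite[section 5]{B}. The heat flow $h=e^{t\Delta}b$ satisfies $\|h(t)\|\le Ct^{-(n+1)/2}$. Hence $\|u-h\|_p\le Ct^{-(n+1)}$ for $u=\Phi(h)$ and $2\le p\le\infty$. Since $n+1>(n+3)/2$, the $G$-invariant flow $u$ has the exact rate of $h$:
$$
\|u(t)\|_p\asymp t^{-(n+3)/2+3/(2p)}\qquad(t\to\infty).
$$
Its datum is the convergent series $\Phi(b)$. If instead $\widehat b$ vanishes on a neighborhood of $\{|\xi|^2\le\Lambda\}$, then the $k$-th term of the series \eqref{conj} is $O(e^{-k\Lambda t})$. We then obtain a convergent analogue of the Foias--Saut expansion, without polynomial factors in $t$.

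\paragraph{Localization is necessary}
The principal value above makes sense because $\widehat b$ has some smoothness, that is, because $b$ decays in space. Without such decay there is no linearization at all.

\begin{proposition}
Let $H$ be the space of real divergence-free fields in $H^m(\R^3)$, $m\ge1$, or in $\dot H^{1/2}(\R^3)$. There is no $C^2$ map $\Phi$ from a neighborhood of $0$ in $H$ to $H$, with $\Phi(0)=0$ and $D\Phi(0)={\rm Id}$, such that $\Phi(e^{t\Delta}b)$ is the strong solution with datum $\Phi(b)$ for all small $b$.
\end{proposition}

\Proof
In the homogeneous case we put $m=1/2$. Suppose that $\Phi$ exists, and extend $Q=\frac12D^2\Phi(0)$ to a bounded complex bilinear map. Let
$$
I_t(b,b')=\frac12\int_0^te^{(t-\tau)\Delta}\,\P\bigl(h\cdot\nabla h'+h'\cdot\nabla h\bigr)(\tau)\,d\tau,\qquad h=e^{\tau\Delta}b,\quad h'=e^{\tau\Delta}b' .
$$
The solution at time $t$ with small datum $a$ is $e^{t\Delta}a-I_t(a,a)+O(\|a\|_H^3)$. Comparing the terms of second order, we get
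$$
I_t(b,b')=e^{t\Delta}Q(b,b')-Q(e^{t\Delta}b,e^{t\Delta}b'),\qquad t>0 .
$$
If $\widehat b$ and $\widehat{b'}$ have compact support, both sides are holomorphic for ${\rm Re}\,t>0$ and continuous up to the imaginary axis. There $e^{t\Delta}$ is unitary, so
\begin{equation}\label{bound}
\|I_{is}(b,b')\|_H\le2\|Q\|\,\|b\|_H\|b'\|_H\qquad(s\in\R).
\end{equation}

We contradict this with an example modeled on Mizohata's condition \cite{Mi}. For large $N$, define two divergence-free fields by
\begin{align*}
\widehat b(\eta)&=N^{1/2}\,(1,-\eta_1/\eta_2,0)&&\hbox{on }\{|\eta_1|\le1/N,\ |\eta_2-2|\le1,\ |\eta_3|\le1\},\\
\widehat{b'}(\eta')&=(-\eta_3'/\eta_1',0,1)&&\hbox{on }\{|\eta_1'-N|\le1,\ |\eta_2'|\le1,\ |\eta_3'|\le1\},
\end{align*}
and by zero elsewhere. Then $\|b\|_H\asymp1$ and $\|b'\|_H\asymp N^m$. Up to a factor of constant modulus, the third component of $\widehat{I_{is}}(\xi)$ is
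$$
\int_0^s\!\!\int e^{2is'\eta\cdot\eta'}\,N^{1/2}\bigl(N+O(1)\bigr)\,d\eta\,ds',\qquad \eta'=\xi-\eta .
$$
Here $\eta$ and $\eta'$ range over the two supports, and the $O(1)$ term is real.

On these supports $|\eta\cdot\eta'|\le6$. For $s=1/12$, the real part of the exponential is therefore at least $1/2$. If $\xi$ lies in the unit cube centered at $(N,2,0)$, the admissible $\eta$ form a set of measure at least $2/N$. Hence $|\widehat{I_{is}}|\ge cN^{1/2}$ on that cube, and $\|I_{is}(b,b')\|_H\ge cN^{m+1/2}$. This contradicts \eqref{bound} as $N\to\infty$.
\endProof

\end{document}
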